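\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\texttt{OPT}}
\newcommand{\alg}{\texttt{ALG}}
\newcommand{\pack}{\texttt{PACK}}
\newcommand{\range}{\mathrm{range}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}

\title{Online metric matching with one sample per request}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider online minimum-cost metric matching with independent requests. There are $n$ servers at arbitrary points of an arbitrary metric space. Then $n$ requests arrive, each drawn from its own distribution, and each must be matched to a free server on arrival. We give an algorithm that sees one sample from each distribution and whose expected cost is $O(\sqrt{\log n})$ times that of the optimal matching in hindsight. An instance of Peserico and Scquizzato shows that this order is optimal, even on the line and even when the distributions are known. The best previous guarantee for general metrics was the adversarial bound $O(\log^2 n)$.
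\end{abstract}

\tableofcontents

\section{Introduction}
In online metric matching, a platform has $n$ servers at known points of a metric space. In each of $n$ periods a request appears. The platform must assign it a free server at once and pay the distance between them. We study the version in which the requests are independent but need not be identically distributed. The benchmark is a clairvoyant who sees all requests in advance.

Our main result is that the optimal competitive ratio in this model is $\Theta(\sqrt{\log n})$. The new part is the upper bound. It holds for every metric and all distributions, with an absolute constant, and the algorithm needs only one sample of each period's request.

\subsection{Motivation}
The standard application is ride-hailing, where servers are cars and costs are pickup distances. Demand moves across a city during the day, so a single request distribution is a poor model. An adversary is a poor model too, because yesterday's requests say something about today's. Independent requests with one sample each capture both facts.

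The models on either side are better understood. For i.i.d.\ requests, a constant ratio was recently obtained in all metrics \cite{FK,FMV,Eleven}. For adversarial requests the ratio is $\Omega(\log n)$ \cite{MNP}. Li, Vitercik and Yang \cite{LVY} studied the model in between. They noted that no $o(\log n)$ ratio was known for nontrivial metrics beyond the i.i.d.\ case, even with known distributions. They obtained one for distributions with bounded densities on a Euclidean cube of fixed dimension other than two. General distributions, general metrics and the plane remained open.

\subsection{Technical challenges and algorithmic techniques}

\subsubsection*{A restricted clairvoyant}
Our plan resembles one in the work of Freund and Zhao on overbooking \cite{FZ}. They face a clairvoyant solution whose dependence on the arrivals is hard to control. So they insert a restricted clairvoyant whose solution is Lipschitz in the arrivals, and prove separately that an online policy can follow it and that the restriction costs little. We have the same difficulty, since one request can change every edge of an optimal matching. Our restricted clairvoyant must ship one unit from each sample to the corresponding request along a prescribed route in a network, and pays only for net flows. A single arrival then changes the flow on each edge by at most one. The two estimates that this plan calls for need arguments different from those in \cite{FZ}.

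\subsubsection*{Borrowing from future periods}
By symmetry between sample and request, the flow on an edge is a simple random walk. Our policy keeps a stock of servers at both ends of the edge, so that opposite shipments cancel. The stock is borrowed from the latest periods whose samples lie nearby. The total cost is governed by the ranges of the walks, which are comparable in expectation to their final values.

\subsubsection*{Adding up scales}
The cost of the network is bounded by a sum over $L=O(\log n)$ distance scales. Each summand is a lower bound on the optimum, up to a constant, and this alone gives a ratio of $O(L)$. To reach $\sqrt L$ we add up test functions with random signs, one per scale. Between two \emph{fixed} points the sum has slope $O(\sqrt L)$. But in a general metric a point can have so many neighbors that, toward one of them, all $L$ slopes agree.

We repair this along a binary tree of blocks of scales. Each block's function is replaced, at finer scales, by local projections onto low-dimensional spaces. The residuals of the projections are almost orthogonal, so the losses multiply to a constant over the whole tree (Lemma \ref{lem:mean}). The low dimension then controls the slope in all directions at once (Lemma \ref{lem:pointwise}).

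\subsection{Related work}

\subsubsection*{Online metric matching}
For adversarial requests, randomized algorithms achieve $O(\log^2 n)$ in general metrics \cite{BBGN} and $O(\log n)$ in doubling metrics \cite{GL}. To our knowledge these were also the best bounds for arbitrary independent requests. Under random arrival order the ratio is $\Theta(\log n)$ \cite{Rag}. The $\Omega(\sqrt{\log n})$ lower bound for the line \cite{PS} happens to use independent requests, so it applies to our model.

The i.i.d.\ model was introduced in \cite{GGPW}. Constant ratios appear in \cite{FK,FMV,Eleven} and extend to an unknown distribution by \cite{Harada}. These results rely on identical distributions. The closest work to ours is \cite{LVY}. Under its smoothness and dimension assumptions its guarantee is stronger than ours, and it does not need to know which sample belongs to which period, whereas we do.

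\subsubsection*{Related and borrowed techniques}
The detour of \cite{FZ}, which our plan resembles, builds on compensated coupling \cite{VB}. Moving the servers onto a sample is from \cite{YY,LVY}. Conditioning on unordered sample--request pairs is standard for single-sample prophet inequalities \cite{RWW}. Our network solves a buy-at-bulk problem \cite{AA} with square-root costs, reserves of servers in a hierarchy appear in \cite{Kanoria}, and our borrowing rule resembles Belady's rule for paging. Multiscale test functions go back to Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, and Theorem \ref{thm:packing} can be read as a version of their lower bound for all metric spaces. Its proof also uses region growing \cite{LR}, Whitney-type gluing, a dyadic decomposition as in the Rademacher--Menshov theorem, and Lipschitz truncation, which was applied to random matching in \cite{AST}.

\subsubsection*{Overview of remaining sections}
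Section \ref{sec:model} defines the model, the policy and the benchmarks. Section \ref{sec:main} derives the main theorem from three auxiliary results, which are proved in Section \ref{sec:proofs}. Appendix \ref{app:lower} recalls the lower bound.

\section{Model}\label{sec:model}

\subsubsection*{Arrivals}
A multiset $S$ of $n\ge2$ servers lies in a metric space with distance $d$. The request in period $t\in\{1,\dots,n\}$ is $X_t\sim\mathcal D_t$. Before period $1$ the algorithm sees $S$ and a sequence of samples $Y_t\sim\mathcal D_t$. All $2n$ variables are independent. The algorithm knows nothing else about the distributions.

\subsubsection*{Objective}
Let $W(A,B)$ be the minimum cost of a perfect matching between multisets $A$ and $B$. We write $\opt=\E\, W(S,X)$, and $\alg$ for the algorithm's expected cost. The algorithm is $\alpha$-competitive if $\alg\le\alpha\,\opt$ on every instance.

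We make two standard simplifications. First, we replace each request and sample by a nearest point of $S$. This moves the requests by at most $W(S,X)$ in total, so it at most doubles $\opt$, and a ratio $\alpha$ afterwards gives $2\alpha+1$ before. Thus the space is finite and known. Second, we let the algorithm move free servers, paying the distance moved, and serve a request with a server standing on it. By the triangle inequality, the resulting matching costs no more than the moves.

Throughout we fix
$$\Lambda=250,\qquad \lambda=100\Lambda,\qquad \gamma=16\lambda,\qquad r_j=\lambda^j,$$
and we scale $d$ so that distinct points are more than $2\Lambda$ apart.

\subsubsection*{Pairs and signs}
Write $\{X_t,Y_t\}=\{x_t^+,x_t^-\}$, naming the two \emph{ends} by a fixed order on the space. Let $\eps_t=1$ if $X_t=x_t^+$ and $\eps_t=-1$ otherwise. If $X_t=Y_t$, let $\eps_t$ be an independent fair sign instead. Given all the pairs, the signs are independent and uniform. We write $\E_\eps$ for expectation over the signs.

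\subsection{Algorithm and benchmark policies}

\subsubsection*{Routes}
We grow a network whose nodes have a level and a location. The nodes of level $0$ are the points of the space. In a period with $x_t^+\ne x_t^-$, start with $u=x_t^+$, $v=x_t^-$, $j=0$, and repeat the following steps.
\begin{enumerate}
\item Add one to the visit count $n_u$ and one to $n_v$. If $u=v$, stop.
\item Call the pair \emph{short} at level $j$ if $d(x_t^+,x_t^-)\le(\Lambda+1)r_j$. If it is short, add one to the count $n_{uv}=n_{vu}$. If in addition $n_{uv}\ge\min\{n_u,n_v\}/\gamma^4$, use the \emph{cross edge} $\{u,v\}$ and stop.
\item Otherwise both ends ascend, $u$ first. The $q$th ascent from a node $u$ has \emph{rank} $i=\lfloor\log_4q\rfloor$ and uses the edge from $u$ to a parent $\pi(u,i)$. This parent is fixed when first needed. It is the oldest node of level $j+1$ and rank $i$ within distance $8\Lambda r_j$ of $u$; if there is none, we create one at the location of $u$. Replace $u,v$ by their parents and $j$ by $j+1$.
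\end{enumerate}
We show in Section \ref{sec:routing} that this terminates. The edges used form a simple path between the two ends, the \emph{route} of period $t$. Routes do not depend on the signs.

An edge $e$ used in round $j$ has \emph{level} $j$ and scale $r_e=r_j$. Its length is at most $8\Lambda r_e$, and a route has at most two edges per level. By induction, each end is within $r_j$ of the level-$j$ node it visits. The \emph{anchor} of an ascent edge is its lower node, and that of a cross edge is a fixed one of its nodes. We traverse each route from $Y_t$ to $X_t$ and call a crossing of $e$ \emph{outbound} if it leaves the anchor. Then
\begin{equation}\label{eq:anchor}
\text{if period $t$ crosses $e$ outbound, then $Y_t$ is within $r_e$ of the anchor of $e$.}
\end{equation}

\subsubsection*{Online borrowing policy}
The policy first moves the servers onto $Y_1,\dots,Y_n$ by an optimal matching, so that each period owns one server. Each edge keeps a stock of servers at each of its two nodes, initially empty. A future period may be \emph{held} by one edge, which has then borrowed its server. The total stock of an edge always equals the number of periods it holds. In period $t$ the policy acts as follows.
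\begin{enumerate}
\item If an edge holds $t$, it \emph{repays}: it moves a server from its stock to $Y_t$.
\item Starting with the server at $Y_t$, follow the route. To cross an edge $e$ from $p$ to $q$, add the current server to the stock of $e$ at $p$, and continue with a server from its stock at $q$. If the stock at $q$ is empty, proceed as follows.
\begin{enumerate}
\item A period $s>t$ is \emph{eligible} if $Y_s$ is within $r_e$ of the anchor of $e$ and $s$ is not held by an edge of scale at least $r_e$.
\item If some period is eligible, $e$ \emph{borrows} the latest one, $s$, and then the crossing is made from stock. The borrowed server is moved to $q$ from $Y_s$, or from the stock of the edge that held $s$ until now. In the second case that edge \emph{loses} a server.
\item If no period is eligible, \emph{carry} the current server from $p$ to $q$.
\end{enumerate}
\item Serve $X_t$ with the current server.
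\end{enumerate}

\subsubsection*{Routed clairvoyant objective}
Let $w_e[t]$ be the number of outbound crossings of $e$ minus the number of other crossings in periods $1,\dots,t$. Let $N_e$ be the total number of crossings, and $\range_e=\max_{0\le t\le n}w_e[t]-\min_{0\le t\le n}w_e[t]$. A clairvoyant who is confined to the routes needs to move only the net flow over each edge. We measure its cost by
$$\calH=\sum_e r_e\,|w_e[n]|.$$

\subsection{Further notation}
We write $B(x,r)$ for the closed ball, and $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. With the pairs fixed, $U$ is the linear span of $\eps_1,\dots,\eps_n$, with inner product $\langle\eta,\eta'\rangle=\E_\eps[\eta\eta']$ and norm $\|\eta\|$. For $\eta\in U$, the symbol $|\eta|$ denotes its random absolute value and $[\eta]_t$ its coefficient of $\eps_t$. Expanding the fourth power gives $\E_\eps\eta^4\le3\|\eta\|^4$.

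\section{Main result}\label{sec:main}
We compare the policy with the routed clairvoyant, and the routed clairvoyant with the optimum. The first comparison holds on every sample path.

\begin{lemma}\label{lem:online}
After its initial move, the online borrowing policy pays $O(\sum_e r_e\,\range_e)$.
\end{lemma}

The second comparison passes through a quantity that depends only on the pairs.

\begin{definition}
A \emph{cell} $c$ consists of a level $j\ge0$, with scale $r_c=r_j$, a center $z_c$, and a nonempty set $T_c$ of periods. Each period in $T_c$ must have one end in $B(z_c,r_c)$ and its other end outside $B(z_c,\Lambda r_c)$. A \emph{packing} is a family of cells in which any two cells of the same level $j$ have centers more than $2\Lambda r_j$ apart. Its value is $\sum_c r_c\sqrt{|T_c|}$. We write $\pack$ for the largest value of a packing.
\end{definition}

The signs create an imbalance of about $\sqrt{|T_c|}$ near $z_c$, which should have to travel a distance of about $r_c$. The next two results say that the routes pay no more than this, and that an optimal matching can save only a factor $\sqrt{\log n}$ by sharing work across scales.

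\begin{lemma}\label{lem:routing}
For every sequence of pairs, $\sum_e r_e\sqrt{N_e}\lesssim\pack$.
\end{lemma}

\begin{theorem}\label{thm:packing}
For every sequence of pairs, $\pack\lesssim\sqrt{\log n}\;\E_\eps W(X,Y)$.
\end{theorem}

Together these give the main result.

\begin{theorem}\label{thm:main}
In every metric space and for all $\mathcal D_1,\dots,\mathcal D_n$, the online borrowing policy is $O(\sqrt{\log n})$-competitive.
\end{theorem}
\begin{proof}
Condition on the pairs. Then $w_e$ is a simple random walk with $N_e$ steps. L\'evy's maximal inequality gives $\E_\eps\max_t|w_e[t]|\le2\E_\eps|w_e[n]|$, and $\E_\eps|w_e[n]|\le\sqrt{N_e}$. Hence the expected cost after the initial move is
\begin{align*}
&\lesssim \sum_e r_e\,\E_\eps\range_e\le4\,\E_\eps\calH\le4\sum_e r_e\sqrt{N_e} \tag{Lemma \ref{lem:online}}\\
&\lesssim\pack \tag{Lemma \ref{lem:routing}}\\
&\lesssim\sqrt{\log n}\;\E_\eps W(X,Y). \tag{Theorem \ref{thm:packing}}
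\end{align*}
The initial move costs $\E\, W(S,Y)=\opt$, and $\E\, W(X,Y)\le2\,\opt$ by the triangle inequality.
\end{proof}

The order of the bound cannot be improved.

\begin{proposition}[Peserico and Scquizzato \cite{PS}]\label{prop:lower}
For every $n$ there are servers and known distributions on the line for which every online algorithm has $\alg\gtrsim\sqrt{\log n}\;\opt$.
\end{proposition}

\section{Proofs of auxiliary results}\label{sec:proofs}
The three subsections are independent of each other. Section \ref{sec:online} charges all moves to loans, Section \ref{sec:routing} proves a recursion over the levels of the network, and Section \ref{sec:packing} constructs a Lipschitz function that certifies Theorem \ref{thm:packing}.

\subsection{Proof of Lemma \ref{lem:online}}\label{sec:online}
Let $b_e$ be the number of times $e$ borrows and $l_e$ the number of servers it loses. A loan, a repayment or a carry at $e$ costs $O(r_e)$, and $e$ repays at most $b_e$ times. So it suffices to count loans and carries.

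Say that $e$ becomes \emph{dry} when it first repays or carries, and let $t_0$ be that period. At that moment no period $s>t_0$ is eligible for $e$. For a carry this is the definition. For a repayment it holds because $t_0$ was the latest eligible period when $e$ borrowed it, and a held period stays held, by edges of increasing scale, until it arrives. For the same reason no period becomes eligible later. Thus all loans of $e$ are made before it is dry.

Consider the last loan that $e$ makes for one of its nodes $q$. Just after that crossing, the stock at $q$ is zero. So the number of loans for $q$ equals the number of servers lost from $q$ so far plus the net number of crossings toward $q$ so far. Adding the two nodes gives $b_e\le\range_e+l_e$. Each loss is caused by a loan at a higher level, so $\sum_e r_el_e\le\lambda^{-1}\sum_e r_eb_e$. Therefore
\begin{equation}\label{eq:loans}
\sum_e r_eb_e\le2\sum_e r_e\,\range_e.
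\end{equation}

Let $o_e$ count the outbound crossings of $e$ in periods after $t_0$, with $o_e=0$ if $e$ is never dry. There are at most $o_e+\range_e$ other crossings in those periods, so $e$ has at most $1+2o_e+\range_e$ carries. By \eqref{eq:anchor}, a period counted in $o_e$ is ineligible only because it is held by an edge of scale at least $r_e$. A period whose last holder has level $J$ thus contributes at most $2\sum_{j\le J}r_j\le4r_J$ to $\sum_e r_eo_e$. It follows that $\sum_e r_eo_e\le4\sum_e r_eb_e$. Since $\range_e\ge1$ for every edge that is used, \eqref{eq:loans} completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:routing}}\label{sec:routing}
All counts are final unless stated otherwise. Let $\Phi_j=\sum_u\sqrt{n_u}$, summed over the nodes of level $j$.

\emph{The edges of level $j$ satisfy $\sum_e\sqrt{N_e}\lesssim\Phi_j$.} The edge from $u$ to $\pi(u,i)$ is used at most $3\cdot4^i$ times and exists only if $4^i\le n_u$. This handles the ascent edges. For a cross edge, consider its last use. Assign it to $(u,i)$, where $u$ is the node with the smaller visit count at that time and this count lies in $[4^i,4^{i+1})$. The edge is used fewer than $4^{i+1}$ times, and the pairs counted by its $n_{uv}$ account for at least $4^i/\gamma^4$ of the first $4^{i+1}$ visits to $u$. So at most $4\gamma^4$ edges are assigned to $(u,i)$. Summing over $i$ gives $O(\sqrt{n_u})$.

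\emph{A recursion for $\Phi_j$.} Let $i(w)$ be the rank of a node $w$ of level $j+1$. Then
\begin{equation}\label{eq:amgm}
\Phi_{j+1}\le\gamma\sum_w2^{i(w)}+\frac1\gamma\sum_w\frac{n_w}{2^{i(w)}}.
\end{equation}
A level-$j$ node $u$ contributes at most $\sum_{i:\,4^i\le n_u}3\cdot2^i\le6\sqrt{n_u}$ to the last sum, so that sum is at most $6\Phi_j$.

For the first sum, let $a_u$ be the number of ascents from $u$. Scan the level-$j$ nodes in order of decreasing $a_u$, and keep a node if it is more than $4\Lambda r_j$ from all nodes kept so far. A node $w$ of rank $i$ sits at a node $u$ with $a_u\ge4^i$. So it is within $4\Lambda r_j$ of a kept node $u'$ with $a_{u'}\ge4^i$. Nodes of equal rank are more than $8\Lambda r_j$ apart and hence get different $u'$. This gives
$$\sum_w2^{i(w)}\le2\sum_{u\text{ kept}}\sqrt{a_u}.$$

Write $a_u=a_u'+a_u''$, where $a_u'$ counts the ascents of short pairs. When a short pair last ascended from $\{u,v\}$, we had $n_{uv}<n_v/\gamma^4$. Hence $a_u'\le\gamma^{-4}\sum_vn_v$, summed over the level-$j$ nodes within $(\Lambda+3)r_j$ of $u$. These neighborhoods are disjoint for kept nodes, so $\sum_{u\text{ kept}}\sqrt{a_u'}\le\Phi_j/\gamma^2$. The periods counted by $a_u''$, if any, form a cell of level $j$ centered at $u$. These cells, over all kept nodes of all levels, form a packing. So $\Psi_j=\sum_{u\text{ kept}}\sqrt{a''_u}$ satisfies $\sum_jr_j\Psi_j\le\pack$, and \eqref{eq:amgm} becomes
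$$\Phi_{j+1}\le\frac8\gamma\Phi_j+2\gamma\Psi_j=\frac{\Phi_j}{2\lambda}+2\gamma\Psi_j.$$

For large $j$ all pairs are short and $\Psi_j=0$. Since $\Phi_j$ is either $0$ or at least $1$, it eventually vanishes, so all routes are finite. Summing the recursion gives $\sum_jr_j\Phi_j\le2\Phi_0+4\gamma\lambda\,\pack$. Finally $\Phi_0\le\pack$, because the visited points, each with the periods that visit it, form a packing of level $0$. \qed

\subsection{Proof of Theorem \ref{thm:packing}}\label{sec:packing}
If $f$ is $K$-Lipschitz, then
\begin{equation}\label{eq:dual}
\sum_t\eps_t\big(f(x_t^+)-f(x_t^-)\big)\le K\,W(X,Y).
\end{equation}
We construct a random $f$ with $K\lesssim\sqrt{\log n}$ for which the left side has expectation $\gtrsim\pack$.

\subsubsection*{Weights and bumps}
We may assume $\pack>0$. Take an optimal packing, and let $J$ be its highest level. Let $L\ge2$ be the least power of two with $\lambda^L\ge8n$, so $L\lesssim\log n$. A period lies in at most two cells of each level. Hence the levels up to $J-L$ have total value at most $4nr_{J-L}\le r_J/2\le\pack/2$. Delete them. From now on, ``cell'' means a cell of one of the remaining $L$ levels. Put
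$$m_t=\sum_{c:\,t\in T_c}\frac{r_c}{\sqrt{|T_c|}},\qquad m=\sum_tm_t\ge\frac{\pack}2 .$$
Let $\mu$ be the probability measure that gives mass $m_t/(2m)$ to each end of each period $t$.

For a cell $c$ define
$$\psi_c(x)=\min\{r_c,\,(6r_c-d(x,z_c))^+\},\qquad \xi_c=|T_c|^{-1/2}\sum_{t\in T_c}\pm\,\eps_t,$$
where the sign is $+$ if $x_t^+$ is the end in $B(z_c,r_c)$. The function $\sum_c\psi_c\xi_c$ is our starting point. It satisfies
\begin{equation}\label{eq:gain}
\Big[\sum_c\big(\psi_c(x_t^+)-\psi_c(x_t^-)\big)\xi_c\Big]_t=m_t .
\end{equation}

Say that $c$ \emph{covers} $x$ if $d(x,z_c)\le10r_c$, and that $c$ is \emph{active} at $x$ if $3r_c\le d(x,z_c)\le8r_c$. At most one cell per level covers $x$. If $c$ is not active at $x$, then $\psi_c$ is constant on $B(x,2r_c)$. Moreover,
\begin{equation}\label{eq:disjoint}
\text{the cells active at $x$ have disjoint sets $T_c$, so their $\xi_c$ are orthonormal.}
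\end{equation}
Indeed, let $c,c'$ be active with $r_{c'}<r_c$. A period in $T_{c'}$ has an end within $9r_{c'}\le r_c$ of $x$. That end is at distance between $2r_c$ and $9r_c$ from $z_c$, which is impossible for a period in $T_c$.

\subsubsection*{Growth classes}
For each cell choose $\rho_c\in\{10,20,\dots,240\}$ to minimize the ratio
$$\mu\big(B(z_c,(\rho_c+10)r_c)\big)\big/\mu\big(B(z_c,\rho_cr_c)\big).$$
The cell has \emph{class} $g\in\{1,2,\dots\}$ if this ratio lies in $[2^{g-1},2^g)$. Multiplying the $24$ ratios shows that $\mu(B(z_c,10r_c))\le2^{-24(g-1)}\mu(B(z_c,\Lambda r_c))$. The balls on the right are disjoint within a level. So the number $\nu_g(x)$ of class-$g$ cells covering $x$ satisfies
\begin{equation}\label{eq:rare}
\int\nu_g\,d\mu\le2^{-24(g-1)}L .
\end{equation}
We carry out the following construction separately for each class $g$, using only the cells of that class, and we omit $g$ from the notation.

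\subsubsection*{Blocks and gluing weights}
Halve the interval of $L$ levels repeatedly. This gives a binary tree of \emph{blocks}. A block $I$ of depth $k$ has $|I|=L2^{-k}$ levels, and $r_I$ denotes its smallest scale. Let $n_I(x)\le|I|$ be the number of cells with level in $I$ that cover $x$. Let $U_I(x)$ be the span of the $\xi_c$ over the cells with level in $I$ that are active at $x$. For blocks of depth $k$ put
$$D=D_{g,k}=\lambda^22^g(k+1)^4,\qquad M=24\cdot2^gD.$$

Call $c$ \emph{near} $x$ if $d(x,z_c)\le(\rho_c+2)r_c$. Say that $c'$ is \emph{above} $c$ if
$$r_{c'}>r_c\quad\text{and}\quad d(z_c,z_{c'})+(\rho_c+5)r_c\le(\rho_{c'}+5)r_{c'}.$$
This relation is transitive, and the cells above $c$ have distinct levels. The cells near $x$ also have distinct levels. Of any two of them, the coarser is above the finer, because $\lambda\ge\Lambda$.

For a block $I$ that is not a leaf, let $\calC_I$ be the set of cells with $r_c\le\lambda^{-|I|}r_I$. Let $\calA_I$ consist of those $c\in\calC_I$ that have fewer than $M$ cells of $\calC_I$ above them. Then at most $M$ cells of $\calA_I$ are near any point.

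Let $\chi_c(x)$ be $1$ if $d(x,z_c)\le\rho_cr_c$, be $0$ if $d(x,z_c)\ge(\rho_c+1)r_c$, and be linear in the distance in between. For $c\in\calA_I$ define
$$\theta_c=\min\Big\{\frac{\chi_c}D,\ \Big(1-\frac1D\sum_{c'\in\calA_I:\,r_{c'}>r_c}\chi_{c'}\Big)^+\Big\}.$$
Then $0\le\theta_c\le1/D$, the function $\theta_c$ is $1/(Dr_c)$-Lipschitz, and for every $\delta>0$,
\begin{equation}\label{eq:theta}
\sum_{c\in\calA_I:\,r_c\ge\delta}\theta_c=\min\Big\{1,\frac1D\sum_{c\in\calA_I:\,r_c\ge\delta}\chi_c\Big\}.
\end{equation}
The next lemma shows that, at most points, the restriction to $\calA_I$ does not stop these weights from reaching one.

\begin{lemma}\label{lem:regular}
There is a set of \emph{regular} points of $\mu$-measure at least $0.995$ with the following property, for every class, every non-leaf block $I$ and every $\delta>0$. If $x$ is regular and is covered by at least $2D$ cells of $\calC_I$ of scale at least $\delta$, then the sum in \eqref{eq:theta} equals $1$ on all of $B(x,\delta)$.
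\end{lemma}
\begin{proof}
Define $\widetilde\chi_c$ like $\chi_c$, with $\rho_c+5$ in place of $\rho_c$, and put
$$\Pi=\prod_{c\in\calA_I}\Big(1+\frac{\widetilde\chi_c}{4\cdot2^g}\Big)\Big(1-\frac{\chi_c}2\Big).$$
We claim that $\int\Pi\,d\mu\le1$. Insert the factors level by level, from coarse to fine. Let $\Pi'$ be the product over the levels coarser than that of $c$. The function $\log\Pi'$ is $3/(\lambda r_c)$-Lipschitz. So on $B(z_c,\Lambda r_c)$ we have $p\le\Pi'\le2p$ for some $p$. The factor of $c$ equals $1$ outside this ball, and the other factors of its level equal $1$ inside it. Inserting it changes the integral by at most
$$\frac{2p}{4\cdot2^g}\,\mu\big(B(z_c,(\rho_c+10)r_c)\big)-\frac p2\,\mu\big(B(z_c,\rho_cr_c)\big)\le0 .$$
This proves the claim. Call $x$ regular if $\Pi(x)\le e^D$ for all classes and blocks. By Markov's inequality, the other points have measure at most $\sum_{g,k}2^ke^{-D_{g,k}}<0.005$.

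Let $x$ be as in the statement. We show that $\sum_{c\in\calA_I:\,r_c\ge\delta}\chi_c(x)\ge2D$. This is clear if the $2D$ covering cells all lie in $\calA_I$. Otherwise one of them, $c_0$, has at least $M$ cells of $\calC_I$ above it. The $M$ coarsest of these lie in $\calA_I$, by transitivity, and have $\widetilde\chi_c(x)=1$. Hence
$$D\ge\log\Pi(x)\ge\frac M{8\cdot2^g}-\sum_{c\in\calA_I}\chi_c(x)=3D-\sum_{c\in\calA_I}\chi_c(x).$$
A cell near $x$ that is finer than $c_0$ has $c_0$ above it, and so is not in $\calA_I$. Thus only scales of at least $\delta$ contribute to the last sum, as required.

Moving from $x$ to a point of $B(x,\delta)$ lowers the sum by at most $\delta\sum_{r_j\ge\delta}1/r_j\le2\le D$. Now apply \eqref{eq:theta}.
\end{proof}

\subsubsection*{The corrected function}
We define a function $F_I$ with values in $U$ for each block. For a leaf $I=\{j\}$, let $F_I=\sum_c\psi_c\xi_c$, summed over the cells of level $j$. If $I$ has children $I_1,I_2$, let $G_I=F_{I_1}+F_{I_2}$. For $c\in\calA_I$ let
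$$V_c=\mathrm{span}\{G_I(z_{c'})-G_I(z_c):\ c'\in\calC_I\text{ is above }c\}.$$
This space has dimension less than $M$. Let $Q_c$ be the orthogonal projection of $U$ onto $V_c^\perp$, and put
$$h_c(x)=Q_c\big(G_I(x)-G_I(z_c)\big),\qquad F_I=G_I-\sum_{c\in\calA_I}\theta_ch_c .$$
The objects $\theta_c,V_c,Q_c,h_c$ all depend on $I$.

For points $y,y'$ at distance $\delta>0$, write $\Delta$ for the value at $y'$ minus the value at $y$. Since $\Delta h_c=Q_c\Delta G_I$, we have
\begin{equation}\label{eq:increment}
\Delta F_I=\Big(\mathrm{Id}-\sum_{r_c\ge\delta}\theta_c(y')Q_c\Big)\Delta G_I-\sum_{r_c\ge\delta}(\Delta\theta_c)\,h_c(y)-\sum_{r_c<\delta}\Delta(\theta_ch_c),
\end{equation}
where all sums are over $\calA_I$. Only cells near $y$ contribute to the first two sums.

\begin{lemma}\label{lem:mean}
Let $x$ be any point and $y,y'\in B(x,r_I)$. Then $\Delta F_I$ lies in $U_I(x)$ and has norm at most $2\sqrt{n_I(x)}\,d(y,y')$. If $I$ is not a leaf, the same holds for $\Delta G_I$, and every $c\in\calA_I$ near $x$ satisfies $h_c(x)\in U_I(x)$ and $\|h_c(x)\|\le2\Lambda\sqrt{n_I(x)}\,r_c$.
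\end{lemma}
\begin{proof}
We prove the claim about $F_I$ by induction from the leaves, on the larger ball $B_I=B(x,(1+1/|I|)r_I)$. At depth $k$ we replace the constant $2$ by
$$A_k=\prod_{i\ge k}\big(1+0.3/(i+1)^2\big)\in[1,2].$$
For a leaf, at most one bump is nonconstant on $B_I$, and it is active at $x$ and $1$-Lipschitz.

Now let $I$ be a non-leaf block of depth $k$, and put $v=A_{k+1}\sqrt{n_I(x)}$. By \eqref{eq:disjoint}, $U_{I_1}(x)\perp U_{I_2}(x)$. So on $B(x,(1+2/|I|)r_I)$ the function $G_I$ is $v$-Lipschitz, with increments in $U_I(x)$. Let $y\in B_I$, and let $c\in\calA_I$ be near $y$. The centers of $c$ and of the cells of $\calC_I$ above $c$ are within $\Lambda\lambda^{-|I|}r_I\le r_I/|I|$ of $y$. Hence
$$V_c\subseteq U_I(x),\qquad h_c(y)\in U_I(x),\qquad \|h_c(y)\|\le v\Lambda r_c.$$
This proves everything except the bound on $\|\Delta F_I\|$.

Let $c,c'\in\calA_I$ be near $y$, with $c'$ above $c$. By transitivity $V_{c'}\subseteq V_c$. In the decomposition
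$$h_{c'}(y)=Q_{c'}\big(G_I(y)-G_I(z_c)\big)+Q_{c'}\big(G_I(z_c)-G_I(z_{c'})\big),$$
the second summand therefore lies in $V_c$ and is orthogonal to $h_c(y)$. The first has norm at most $v\Lambda r_c$. Thus
$$\big|\langle h_{c'}(y)/r_{c'},\,h_c(y)/r_c\rangle\big|\le v^2\Lambda^2\,r_c/r_{c'} .$$
So the Gram matrix of the vectors $h_c(y)/r_c$, for $c$ near $y$, has absolute row sums at most $2v^2\Lambda^2$. Its operator norm obeys the same bound.

We now bound the three parts of \eqref{eq:increment} for $y,y'\in B_I$. The operator in the first part is a contraction, since the weights sum to at most $1$. That part has norm at most $v\delta$. The second part combines at most $M$ of the vectors $h_c(y)/r_c$ with coefficients of size at most $\delta/D$. Its norm is at most $2v\Lambda\sqrt M\delta/D$. The third part has at most one nonzero term per level at each of $y$ and $y'$, so its norm is at most $4v\Lambda\delta/D$. Finally,
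$$\frac{6\Lambda\sqrt M}D=\frac{6\Lambda\sqrt{24}}{\lambda(k+1)^2}\le\frac{0.3}{(k+1)^2},$$
which completes the induction.
\end{proof}

Let $F$ be the sum, over all classes, of $F_I$ for the root block $I$. Then $F$ is a sum of \emph{terms}: the bumps $\psi_c\xi_c$ and the corrections $-\theta_ch_c$ of all blocks. Each term has a scale $r_c$.

The corrections are small. By Lemma \ref{lem:mean}, a block $I$ satisfies $\sum_c\theta_c(x)\|h_c(x)\|\le2\Lambda\sqrt{|I|}\,\lambda^{-|I|}r_I$. By \eqref{eq:disjoint}, an element $\eta\in U_I(x)$ has $[\eta]_t=0$ unless $t\in T_{c'}$ for a cell $c'$ of this class with level in $I$ that is active at $x$. In that case $|[\eta]_t|\le\|\eta\|/\sqrt{|T_{c'}|}$, and $r_I\le r_{c'}$. Each cell belongs to one block of each size, and $\sum_{s\ge2}2\Lambda\sqrt s\,\lambda^{-s}<0.01$. So at any point, the coefficients of $\eps_t$ in all corrections have absolute sum at most $0.01m_t$. With \eqref{eq:gain}, this gives, for all $x$ and $t$,
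\begin{equation}\label{eq:coefficients}
\sum_{\text{terms }\tau}\big|[\tau(x)]_t\big|\le1.01\,m_t,\qquad \big[F(x_t^+)-F(x_t^-)\big]_t\ge0.98\,m_t .
\end{equation}

Next we bound the slope of $F$ in all directions at once. Let $R(x,\delta)$ be the sum of $|\tau(x)|$ over the terms $\tau$ of scale less than $\delta$.

\begin{lemma}\label{lem:pointwise}
There are random variables $Z(x)\ge0$ with $\int\E_\eps Z\,d\mu\lesssim\sqrt L$ such that, for all signs and every regular $x$,
\begin{enumerate}[label=(\roman*)]
\item $R(x,\delta)\le2\delta Z(x)$ for all $\delta>0$;
\item $|F(y)-F(x)|\le3\delta Z(x)+R(y,\delta)$ for all $y\ne x$, where $\delta=d(x,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a leaf $I$, let $Z_I(x)=|\xi_c|$ if a cell $c$ of that level covers $x$, and let $Z_I(x)=0$ otherwise. For any other block, fix an orthonormal basis $\mathcal B_c$ of each $V_c$ and let
$$Z_I(x)=\sum_{c\in\calA_I\text{ near }x}\Big(\frac{|h_c(x)|}{r_c}+2\sqrt{n_I(x)}\sum_{\eta\in\mathcal B_c}|\eta|\Big).$$
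In both cases $(\E_\eps Z_I(x)^4)^{1/4}\lesssim M^2\sqrt{n_I(x)}$, by Lemma \ref{lem:mean}. In particular $Z_I(x)=0$ when $n_I(x)=0$. Define
$$Z(x)=\sum_g\sum_k6D_{g,k}\max_{I\text{ of depth }k}Z_I(x),$$
where the maximum refers to class $g$. Bounding a maximum by the $\ell_4$ norm gives
$$\E_\eps\max_IZ_I(x)\lesssim M^2\Big(\sum_In_I(x)^2\Big)^{1/4}\le M^2\big(L2^{-k}\nu_g(x)\big)^{1/4}.$$
We have $DM^2\lesssim2^{5g}(k+1)^{12}$. By Jensen's inequality and \eqref{eq:rare},
$$\int\E_\eps Z\,d\mu\lesssim\sqrt L\,\sum_{g,k}2^{5g}(k+1)^{12}\,2^{-k/4}\,2^{-6g}\lesssim\sqrt L .$$

Fix a regular $x$, a class and $\delta>0$. Call a block \emph{relevant} if some cell with level in the block and scale at least $\delta$ covers $x$. Call a non-leaf block \emph{closed} if it meets the hypothesis of Lemma \ref{lem:regular}, and \emph{open} otherwise. At most $2D+1$ blocks of each depth are both relevant and open. Indeed, suppose that $2D+1$ relevant blocks of the depth of $I$ are finer than $I$. At least $2D$ of them are not adjacent to $I$, so their cells lie in $\calC_I$, and $I$ is closed.

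(i) A term of scale $r_j$ that belongs to the block $I$ has absolute value at most $r_jZ_I(x)$ at $x$. If it is a correction and is nonzero at $x$, then $I$ is relevant for $\delta=r_{j+1}$. It is also open for this $\delta$, since otherwise the coarser weights would already sum to $1$. If it is a bump, then $I$ is the leaf $\{j\}$. Each block has at most one nonzero term of each scale at $x$. So the terms of scale $r_j$, over all classes, contribute at most $r_jZ(x)$. Summing over $r_j<\delta$ proves (i).

(ii) Apply \eqref{eq:increment} to the pair $x,y$. Its first part equals
$$\Big(1-\sum_{r_c\ge\delta}\theta_c(y)\Big)\Delta G_I+\sum_{r_c\ge\delta}\theta_c(y)\sum_{\eta\in\mathcal B_c}\langle\Delta G_I,\eta\rangle\,\eta .$$
The first coefficient lies in $[0,1]$ and is zero if $I$ is closed. If $\calA_I$ has a cell of scale at least $\delta$, then $\delta\le r_I$, so $\|\Delta G_I\|\le2\sqrt{n_I(x)}\,\delta$ by Lemma \ref{lem:mean}. In that case $I$ is relevant unless $n_I(x)=0$. Let $R_I$ be the part of $R(x,\delta)+R(y,\delta)$ that comes from the terms belonging to $I$. We obtain
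$$|\Delta F_I|\le\mathbf 1_{\{I\text{ open}\}}\big(|\Delta F_{I_1}|+|\Delta F_{I_2}|\big)+\mathbf 1_{\{I\text{ relevant}\}}\,\delta Z_I(x)+R_I .$$
For a leaf, the same inequality holds without the first summand.

Unroll this from the root. A variable $Z_I(x)$ appears only if $I$ is the root or the child of a relevant open block. There are at most $6D_{g,k}$ such blocks of depth $k$. Summing over the classes gives $|\Delta F|\le\delta Z(x)+R(x,\delta)+R(y,\delta)$, and (i) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
Call $x$ \emph{good} if it is regular and $Z(x)\le\kappa$, and let $p(x)$ be the probability that $x$ is not good. By Lemmas \ref{lem:regular} and \ref{lem:pointwise} and Markov's inequality, we can choose $\kappa\lesssim\sqrt L$ so that $\int p\,d\mu\le0.01$. Define
$$q(y)=\sup_{\delta>0}\big(R(y,\delta)-2\kappa\delta\big)^+,\qquad f(x)=\min_y\big\{F(y)+q(y)+5\kappa\,d(x,y)\big\}.$$
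The function $f$ is $5\kappa$-Lipschitz. If $x$ is good, then $q(x)=0$ by Lemma \ref{lem:pointwise}(i). By part (ii), every $y$ then has $F(y)+q(y)+5\kappa\,d(x,y)\ge F(x)$. Hence $f(x)=F(x)$ at good points.

Let $\partial_t$ denote half the difference between the values at $\eps_t=1$ and at $\eps_t=-1$, with the other signs fixed. By \eqref{eq:coefficients}, $|\partial_tF|$ and $|\partial_tq|$ are at most $1.01m_t$ everywhere, so $|\partial_tf|\le2.02m_t$. Therefore $\partial_t\big(f(x_t^+)-f(x_t^-)\big)$ is always at least $-4.04m_t$. It is at least $0.98m_t$ if both ends are good for both values of $\eps_t$. This event fails with probability at most $2p(x_t^+)+2p(x_t^-)$. Since $\E_\eps[\eps_t\phi]=\E_\eps\,\partial_t\phi$ for every function $\phi$ of the signs, \eqref{eq:dual} gives
\begin{align*}
5\kappa\,\E_\eps W(X,Y)&\ge\sum_tm_t\Big(0.98-10.04\big(p(x_t^+)+p(x_t^-)\big)\Big)\\
&=m\Big(0.98-20.08\int p\,d\mu\Big)\ge\frac m2\ge\frac{\pack}4 .
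\end{align*}
As $\kappa\lesssim\sqrt{\log n}$, the theorem follows.
\end{proof}

\section{Conclusion}
The competitive ratio of online metric matching with independent requests is $\Theta(\sqrt{\log n})$, and one sample per period suffices to attain it. The model is therefore strictly harder than the i.i.d.\ model, and strictly easier than the adversarial and random-order models. The proof follows a clairvoyant who is restricted to fixed routes, and bounds the price of that restriction in every metric space.

Several questions remain. Our constant is very large, and we have not tried to reduce it. The policy needs to know the period of each sample, and we do not know whether unlabeled samples suffice. The bound $\E\, W(X,Y)\le2\,\opt$ needs equally many servers and requests, so surplus servers require a different argument. Finally, for bounded densities in the plane, Theorem \ref{thm:main} improves the known ratio from $O(\log n)$ to $O(\sqrt{\log n})$, but it does not decide whether a constant is possible there, a question raised in \cite{LVY}.

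\appendix
\section{Proof of Proposition \ref{prop:lower}}\label{app:lower}
The instance and the argument are due to \cite{PS}. We include them to confirm that they fit our model.

Let $n=2^L-1$ and place the servers at $1,\dots,n$. Requests come in rounds $i=1,\dots,L$. In round $i$, split $[0,2^L]$ into intervals of length $2^i$ and draw one independent uniform request from each.

When round $i$ starts, $2^{L-i+1}-1$ servers are free. The points within $2^{i-3}$ of one of them have total length less than $2^{L-1}$. So in expectation at least $2^{L-i-1}$ requests of the round cost $2^{i-3}$ or more. Hence $\alg\ge L2^L/16$.

For $s\in[0,2^L)$, the number of requests in $[0,s]$ has variance at most $L/4$, and its mean is within $1$ of the number of servers in $[0,s]$. On the line, the optimal cost is the integral over $s$ of the absolute difference of these two counts. Thus $\opt\le2^L(1+\sqrt L/2)$, and $\alg/\opt\ge\sqrt L/24$.

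For other $n$, take the largest $L$ with $2^L-1\le n$. Place the extra servers at $0$, and begin with equally many deterministic requests at $0$. Both estimates are unchanged. \qed

\end{document}
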